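\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}
\def\CC{\mathcal C}\def\RR{\mathcal R}\def\FF{\mathcal F}
\def\PP{\mathcal P}\def\MM{\mathcal M}\def\EE{\mathcal E}
\def\b{\beta}\def\s{\sigma}\def\e{\varepsilon}\def\k{\kappa}
\def\D{\Delta}\def\l{\lambda}\def\t{\tau}
\def\<{\langle}\def\>{\rangle}
\def\TAP{\operatorname{TAP}}

\begin{document}
\title[Slow cooling of continuously cascading spin glasses]
{Slow cooling of continuously cascading spherical spin glasses: equilibration in dimension-free time and Parisi's fluctuation-dissipation ratio}
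\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C44, 82D30}
\keywords{Spherical spin glass, Langevin dynamics, simulated annealing, full replica symmetry breaking, aging, TAP states}

\begin{abstract}
We consider the Langevin dynamics of the spherical mixed $p$-spin models with full replica symmetry breaking, cooled from infinite temperature. We prove that if the cooling speed is below a constant that does not depend on the size $N$ of the system, then the law of the process stays within relative entropy $\e N$ of the Gibbs measure at all times, down to any prescribed temperature. In particular, simulated annealing finds near ground states of these models in dimension-free time. We also prove that the system violates the fluctuation-dissipation theorem by a factor equal to Parisi's function, in the sense of the moments present in the mixture. This is the correspondence between aging and statics predicted in the physics literature. For an arbitrary mixture, the same results hold above the dynamical critical temperature. The main step is a linear inequality between the energy deficit and the free energy deficit of metastable distributions.
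\end{abstract}
\maketitle

\section{Introduction}

A spin glass at low temperature has two descriptions. The static one arranges the Gibbs measure into a cascade of states, encoded by Parisi's distribution function $x$. The dynamic one starts from \emph{aging}: the system keeps relaxing on every accessible time scale, and its response and correlation functions do not obey the fluctuation-dissipation theorem. When the cascade has finitely many levels, the two descriptions are expected to differ, since the dynamics stalls at a threshold energy \cite{CK1}. When it has a continuum of levels (full replica symmetry breaking), they are expected to agree \cite{CK2,FM}. The energy should approach its equilibrium value on time scales that do not grow with the system, and the fluctuation-dissipation theorem should fail by exactly the factor $x$. Franz, M\'ezard, Parisi and Peliti \cite{FMPP} explained how the second prediction follows from the first. Their argument is the basis of attempts to measure $x$ in experiments.

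Rigorous work has mostly dealt with other situations. Activated aging is known for the Metropolis dynamics of the REM \cite{CW,Ga} and for the Random Hopping Dynamics of $p$-spin models \cite{BBC,BG}. Fontes and Gayrard \cite{FG} took up a model in which the cascade matters, the two-level GREM. They found the exponentially long time scales on which its Random Hopping Dynamics comes close to equilibrium, and pointed to the correlated $p$-spin models and to physically realistic dynamics as the remaining difficulty. For Langevin dynamics on the sphere, aging is known in the quadratic model \cite{BDG1}. The limiting equations are known for mixed models \cite{BDG2} and have been solved at high temperature \cite{DGM}. Sellke \cite{Se} proved that the pure models reach the threshold energy at low temperature. Simulated annealing is known to equilibrate in parts of the replica symmetric phase \cite{HMRW} (see \cite{HLY} for the SK model). Under full replica symmetry breaking, Subag \cite{Su1} reached the ground state by a specially designed algorithm that follows the Hessian. To our knowledge, it has remained open whether the physical dynamics does so. See \cite{LCLR} for the present state of the physics literature on mixed models.

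In this paper we prove both predictions for slowly cooled spherical models with a continuous cascade. The dynamics is the usual one, and the cooling schedule is arbitrary apart from a bound on its speed.

\subsection{The model}\label{s:model}
Let $\xi(r)=\sum_{k\ge2}\gamma_k^2r^k$, with $\gamma_k\ge0$ and $0<\xi(3)<\infty$. Let $g=(g_k)_{k\ge 2}$ be tensors $g_k\in(\R^N)^{\otimes k}$ with independent standard Gaussian entries, and set
\[
h=\sum_{k\ge2}h_k,\qquad h_k(\s)=\gamma_kN^{-1/2}\<g_k,\s^{\otimes k}\>,\qquad \s\in\R^N .
\]
Thus $\E\, h(\s)h(\s')=\xi(\s\cdot\s')/N$. Write $S_\rho=\{|\s|^2=\rho\}$, and let $\l_\rho$ be the uniform probability measure on $S_\rho$. The Hamiltonian is $-Nh$, and the Gibbs measure $\pi_\b$ on $S_1$ is proportional to $e^{N\b h}\l_1$. Spheres with $\rho\ne1$ appear only in the proofs.

Langevin dynamics on $S_\rho$, at a possibly time-dependent inverse temperature, is
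\begin{equation}\label{sde}
dX_t=\big(\b_t\nabla h(X_t)-\k(X_t)X_t\big)dt+2\,dW_t,\qquad dW_t=(2N)^{-1/2}P^\perp_{X_t}dB_t .
\end{equation}
Here $B$ is a standard Brownian motion in $\R^N$, $P^\perp_\s$ is the projection orthogonal to $\s$, and
\[
\k(\s)=\rho^{-1}\big(\b_t\,\s\cdot\nabla h(\s)+1-1/N\big).
\]
Multiplying $X$ by $\sqrt N$ gives the customary normalization.

Fix $\b_f<\infty$. A \emph{schedule of speed $v$} is a nondecreasing $v$-Lipschitz function $t\mapsto\b_t\in[0,\b_f]$ with $\b_0=0$. It may stay constant from some time on. The \emph{cooled process} is the solution of \eqref{sde} on $S_1$ with $X_0\sim\l_1$. We write $\mu_t$ for the law of $X_t$ given $g$, and $D(\cdot\|\cdot)$ for relative entropy.

\subsection{Falling out of equilibrium; heuristics}
Let $\delta=N^{-1}D(\mu_t\|\pi_{\b_t})$. By the second law, $d\delta/d\b$ is at most the energy deficit $\pi_\b(h)-\mu_t(h)$. Convexity bounds this deficit by $C\sqrt\delta$. That is not enough, because the equation $\delta'=C\sqrt\delta$ has nonzero solutions starting from $0$. We need a bound that is \emph{linear} in $\delta$.

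A slowly cooled system is a mixture of metastable states. Each state is a band around a critical point $m$ of the Thouless--Anderson--Palmer (TAP) free energy. Suppose that the energy of the centers $m$ falls short of the optimum by $d$, and that there are $e^{N\Sigma}$ centers. Roughly, the energy deficit is then $d$ and $\delta=\b d-\Sigma$. So it suffices to show that $\Sigma\le bd$ for some $b<\b$.

To do so we observe that the same centers carry metastable states of an auxiliary system, which has inverse temperature $b$ and lives on a slightly larger sphere. These states are essentially disjoint, because the auxiliary dynamics recovers the center from a single sample. Their total weight is therefore at most the partition function of the auxiliary system, and this gives the bound on $\Sigma$.

Counting states by changing the temperature at which they are weighed is an idea of Monasson \cite{Mo}. Our TAP bounds adapt Subag's method of many orthogonal replicas \cite{Su2}. The use of small entropy production in place of mixing goes back to \cite{CDK}, and was developed for Markov chains in \cite{LMRRW}. Dynamics started in a band around a critical point was studied in \cite{DS}.

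\subsection{Aging results}
The correlation and response functions of the cooled process are
\[
\CC_N(t,s)=\E\,X_t\cdot X_s,\qquad \RR_N(t,s)=\partial_s\,\E\,X_t\cdot W_s,\qquad s\le t,
\]
where $\E$ averages over everything. By Girsanov's formula, $\RR_N(t,s)$ is the mean response of a coordinate at time $t$ to a force applied to that coordinate at time $s$. In equilibrium $\RR=\partial_s\CC$. The prediction for an aging system is
\begin{equation}\label{pred}
\b_s\RR(t,s)=\b_t\,x_{\b_t}\big(\CC(t,s)\big)\,\partial_s\CC(t,s),
\end{equation}
with $x_\b$ the Parisi function. Theorem \ref{t:fdt} establishes \eqref{pred}, tested against powers of $\CC$, in the limit of slow cooling.

\subsection{Organization}
Section \ref{s:main} states the main results. Section \ref{s:meta} states three propositions on metastable states. Sections \ref{s:tools} and \ref{s:basic} prepare their proofs, which are given in Section \ref{s:proofs}. Section \ref{s:thm} deduces the equilibration results, and Section \ref{s:aging} the aging result.

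\section{Slow cooling. Main results}\label{s:main}

\subsection{Choice of parameters}
Set
\[
\D(r)=\xi''(r)^{-1/2},\qquad \b_d^{-2}=\sup_{0<r<1}\frac{\xi'(r)(1-r)}{r}.
\]
The number $1/\b_d$ is the dynamical critical temperature. Throughout the paper we assume one of the following:
\begin{itemize}
\item[(A)] $\D$ is concave on $(0,1]$, and $\b_f$ is arbitrary;
\item[(B)] $\xi$ is arbitrary, and $\b_f<\b_d$.
\end{itemize}
Condition (A) is the condition for full replica symmetry breaking. It forces $\xi''(0)>0$. Examples are $\xi(r)=r^2+ar^4$ with $a\le1/12$, and $\xi''(r)=(1-ar)^{-1}$ with $0<a<1/3$. In the second example all $\gamma_k$ are positive.

Let $y_\b(r)=\min\{1-r,\D(r)/\b\}$ in case (A), and $y_\b(r)=1-r$ in case (B). The two definitions agree when both cases apply, since $\b_d\le\D(0)$. Put
\[
x_\b=-y_\b',\qquad e(\b)=\b\int_0^1\xi''(r)y_\b(r)\,dr,\qquad \FF(\b)=\int_0^\b e(a)\,da .
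\]
These are the Parisi function, the equilibrium energy and the equilibrium free energy. In case (A) with $\b>\D(0)$, let $q_\b\in(0,1)$ solve $\b(1-q)=\D(q)$. Then $x_\b=-\D'/\b<1$ on $[0,q_\b)$, and $x_\b=1$ on $(q_\b,1]$.

\subsection{Equilibration and aging}

\begin{theorem}[Equilibration]\label{t:main}
For every $\e>0$ there is $v>0$, independent of $N$, such that the following holds with probability tending to one as $N\to\infty$. For every schedule of speed $v$ and every $t\ge0$,
\[
\tfrac1N D(\mu_t\|\pi_{\b_t})\le\e\qquad\text{and}\qquad|\mu_t(h)-e(\b_t)|\le\e .
\]
\end{theorem}

\begin{corollary}[Ground states]\label{c:gs}
Assume \textup{(A)}. For every $\e>0$ there are $\b_f$ and $T$, independent of $N$, such that under the schedule $\b_t=\b_f\min(t/T,1)$ we have $h(X_T)\ge\max_{S_1}h-\e$ with probability tending to one.
\end{corollary}

\begin{theorem}[Fluctuation-dissipation ratio]\label{t:fdt}
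Let $\gamma_k>0$. For every $\e>0$ there is $v>0$ such that, for every schedule of speed $v$ and every $t\ge0$,
\[
\limsup_{N\to\infty}\left|\int_0^t\b_s\RR_N(t,s)\,\CC_N(t,s)^{k-1}ds-\b_t\int_0^1x_{\b_t}(r)\,r^{k-1}dr\right|\le\e .
\]
\end{theorem}

\begin{remark}
If all $\gamma_k$ are positive, Theorem \ref{t:fdt} is \eqref{pred} tested against every polynomial in $\CC$ that vanishes at $0$. Overlaps $r<q_\b$ are then governed by the effective inverse temperature $-\D'(r)$, which does not depend on the bath. When $\D$ is strictly concave, there is a continuum of such temperatures. The theorem holds for every $t$, so the violation persists however long one waits after the cooling has stopped.
\end{remark}

\begin{remark}
Condition (A) cannot be dropped from Corollary \ref{c:gs}. Algorithms that are Lipschitz in the disorder, a class designed to cover dynamics on bounded time scales, do not exceed the energy $\int_0^1\sqrt{\xi''}$ \cite{HS1,HS2}. This is below the ground state energy when (A) fails \cite{ChS,HS1}. So annealing finds the ground state in every spherical model in which any such algorithm does. These facts are not used below.
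\end{remark}

\begin{remark}
We do not treat an instantaneous quench, nor Ising spins. The proof uses that the free energy of a band depends on its center $m$ only through $h(m)$ and $|m|$. Also, equilibration is meant in relative entropy per spin, which is much weaker than total variation.
\end{remark}

\section{Metastable states. Main results}\label{s:meta}

In this section $\b\in[0,\b_f]$ is constant and $\rho\in(1/2,3/2)$. Let $P_t$ be the semigroup of \eqref{sde}, let $E_\s$ be the expectation given $g$ and $X_0=\s$, and put $m_t(\s)=E_\s X_t$. For a probability measure $\mu$ on $S_\rho$, with density $\varphi$ relative to the Gibbs measure on $S_\rho$, define
\[
F(\mu)=\b\mu(h)-\tfrac1ND(\mu\|\l_\rho)+\tfrac12\log\rho,\qquad I(\mu)=N^{-2}\mu\big(|\nabla\log\varphi|^2\big).
\]
A sequence $\mu_N$ of finite entropy is \emph{metastable} if $F(\mu_NP_t)-F(\mu_N)\to0$ for every $t$. For $q<\rho$ and $|m|^2<\rho$ set
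\begin{align*}
\zeta(q)&=\xi(\rho)-\xi(q)-\xi'(q)(\rho-q),& f(q)&=\tfrac{\b^2}2\zeta(q)+\tfrac12\log(\rho-q),\\
\Psi(q)&=\frac1{\rho-q}+\b^2\big(\xi'(\rho)-\xi'(q)\big),&\TAP(m)&=\b h(m)+f(|m|^2).
\end{align*}
We add the subscripts $\b,\rho$ when needed. Note that $\Psi=2\partial_\rho f$, and that $\Psi'(q)$ has the sign of $\D(q)-\b(\rho-q)$. With $q=|m|^2$ and $\ell=\b(\rho-q)$, we have for $\b>0$
\begin{equation}\label{gradtap}
\b^{-1}\nabla\TAP(m)=\nabla h(m)-\big(\ell^{-1}+\ell\,\xi''(q)\big)m .
\end{equation}
Let $\PP(\b,\rho)$ be the limit of $\sup_\mu F(\mu)$, given in \eqref{cs2} below.

Sections \ref{s:tools} and \ref{s:basic} contain countably many estimates that hold with probability tending to one. By a diagonal argument, we fix events $\Omega_N$ of probability tending to one on which all of them hold with deterministic errors $o(1)$. In the next three propositions, $g\in\Omega_N$ is an arbitrary deterministic sequence, and $N\to\infty$ along an arbitrary subsequence.

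\begin{proposition}[Structure]\label{p:struct}
Let $\mu_N$ be metastable. Along a further subsequence, for every $\t_N\to\infty$ slowly enough, the quantities $m=m_{\t_N}(\s)$ and $q=|m|^2$ satisfy, in $\mu_N$-probability,
\begin{itemize}
\item[(i)] $h(\s)=h(m)+\b\zeta(q)+o(1)$;
\item[(ii)] $\k(\s)=\Psi(q)+o(1)$ and $\b(\rho-q)\sqrt{\xi''(q)}\le1+o(1)$;
\item[(iii)] $|\nabla\TAP(m)|=o(1)$.
\end{itemize}
\end{proposition}

\begin{proposition}[Counting]\label{p:count}
Let $\b>0$ and $0\le q<\rho$, and suppose that $\b(\rho-r)<\D(r)$ for $q<r\le\rho$. Let $\e>0$. Let $\MM_N\subset\R^N$ be nonempty $\e$-separated sets on which, uniformly, $|m|^2\to q$, $h(m)\to h_*$ and $|\nabla\TAP(m)|\to0$. Then
\[
\limsup_N\tfrac1N\log|\MM_N|\le\PP(\b,\rho)-\b h_*-f(q).
\]
\end{proposition}

\begin{proposition}[Linear inequality]\label{p:lin}
There is $K=K(\xi,\b_f)$ such that, for every $\b\le\b_f$ and every metastable sequence $\mu_N$ on $S_1$,
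\[
e(\b)-\mu_N(h)\le K\big(\FF(\b)-F(\mu_N)\big)+o(1).
\]
\end{proposition}

\section{Metastable states. Key tools}\label{s:tools}

\subsection{The diffusion}
Let $\|g\|=N^{-1/2}\sum_k\gamma_kk^32^{k/2}\|g_k\|_{\rm inj}$, where $\|\cdot\|_{\rm inj}$ is the injective tensor norm. This bounds $h$, each $h_k$, and their first three derivatives on $\{|\s|^2\le2\}$. It has bounded mean, by a net argument, and it is $CN^{-1/2}$-Lipschitz in $g$. So $\|g\|\le C$ with probability tending to one, and $\sup_N\E e^{a\|g\|}<\infty$ for every $a$. The matrix $\nabla^2h(0)$ is a multiple of a GOE matrix, so we also have $\|\nabla^2h(0)\|\le2\sqrt{\xi''(0)}+o(1)$.

Constants $C$ may depend on $\xi$, on $\b_f$ and on a fixed time horizon $T$, but not on $N$. When we integrate over $g$, they are of the form $C'e^{C'\|g\|}$, so all their moments are bounded. We use four standard facts.

\smallskip
\noindent(D1) \emph{Stability.} Let $(X,W)$ and $(X',W')$ solve \eqref{sde} with the same $B$ and with data $(\s,g,\b)$ and $(\s',g',\b')$. Let $X'$ have an additional tangential drift $u$. By Gronwall's lemma,
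\[
E\sup_{t\le T}\big(|X_t-X_t'|^2+|W_t-W_t'|^2\big)\le C\Big(|\s-\s'|^2+\|g-g'\|^2+|\b-\b'|^2+E\int_0^T|u|^2\Big).
\]
Also $E|X_t-X_s|^2+E|W_t-W_s|^2\le C|t-s|$.

\smallskip
\noindent(D2) \emph{Concentration.} Given $g$ and $X_0$, a $1$-Lipschitz function of finitely many $X_t,W_t$ has variance at most $C/N$. Indeed, by (D1) its conditional expectation at time $s$ is $C$-Lipschitz in $(X_s,W_s)$, so the corresponding martingale has bracket at most $C/N$. In particular, the covariance matrix of $X_t$ has operator norm at most $C/N$. Scalar products among these vectors, their independent copies and bounded deterministic vectors have variance $O(1/N)$.

\smallskip
\noindent(D3) \emph{Entropy.} Along \eqref{sde},
\[
\frac d{dt}F_{\b_t}(\mu_t)=\dot\b_t\,\mu_t(h)+I_{\b_t}(\mu_t).
\]
At constant $\b$, the Bakry--\'Emery curvature is bounded below by $-C$, so $I(\mu P_t)\le e^{Ct}I(\mu)$ \cite{BGL}. The measures $\mu P_t$ are transported by the velocity field $-N^{-1}\nabla\log\varphi_t$, whose mean square is $I(\mu P_t)$. Hence $\mu$ and $\mu P_t$ can be coupled with mean square distance at most $t\,(F(\mu P_t)-F(\mu))$.

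\smallskip
\noindent(D4) \emph{Time reversal} \cite{HP}. At constant $\b$, the process run backwards from time $T$ solves \eqref{sde} with a new Brownian motion and the additional drift $u=2N^{-1}\nabla\log\varphi_t$. Thus $E\int_0^T|u|^2=4(F(\mu P_T)-F(\mu))$. If the initial density is not smooth, we use this on $[s,T]$ and let $s\downarrow0$.

\begin{lemma}\label{l:rev}
Let $\mu_N$ be metastable and $X_0\sim\mu_N$. Put $\CC_\s(t)=\s\cdot m_t(\s)$. For fixed $s\le t$, the following tend to zero in $L^2$:
\begin{itemize}
\item[(i)] $\phi_N(X_t)-\phi_N(X_0)$, for any uniformly Lipschitz functions $\phi_N$;
\item[(ii)] $X_s\cdot X_t-\CC_{X_0}(t-s)$ and $m_s(X_0)\cdot m_t(X_0)-\CC_{X_0}(s+t)$;
\item[(iii)] $X_t\cdot W_s-X_t\cdot(X_s-X_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a time $a$. Let $Y$ solve \eqref{sde} from $Y_0=X_a$, driven by the Brownian motion of the reversed process. Given $X_a$, the process $Y$ is an independent copy of $X_{a+\cdot}$. By (D1) and (D4), $E|Y_a-X_0|^2\to0$.

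Take $a=t/2$. By (D2), both $\phi_N(X_0)$ and $\phi_N(X_t)$ are close to $P_a\phi_N(X_a)$. This is (i).

Next, $X_s\cdot X_t$ is close to $\CC_{X_s}(t-s)$ by (D2). Taking $a=s$, we see that $X_0\cdot X_{s+t}$ is close to $m_s(X_s)\cdot m_t(X_s)$. The functions $\CC_\s(t-s)$ and $m_s(\s)\cdot m_t(\s)$ are Lipschitz in $\s$, so (ii) follows from (i).

Finally, subtract the backward equation for $X_0-X_s$ from the forward equation for $X_s-X_0$. The common drift cancels, and we get
\[
W_s=X_s-X_0+\widetilde W+\tfrac12\int_0^su .
\]
Here $\widetilde W$ is the increment over $[0,s]$ of the backward analogue of $W$. The vector $X_t$ is known to the backward filtration at time $s$, so $E(X_t\cdot\widetilde W)^2\le C/N$. This gives (iii).
\end{proof}

\subsection{The free energy}
We use the Crisanti--Sommers formula \cite{CS}, proved by Talagrand \cite{Ta} and, for general mixtures, by Chen \cite{Ch}. Let $h^\vartheta$ be the field with mixture $\vartheta$, where $\vartheta(2)<\infty$. Then, in mean and in probability,
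\begin{equation}\label{cs1}
\frac1N\log\int e^{Nh^\vartheta}d\l_1\longrightarrow\inf_y\ \frac12\int_0^1\Big(\vartheta''y+\frac1y-\frac1{1-r}\Big)dr .
\end{equation}
The infimum is over concave nonincreasing functions $y$ that equal $1-r$ near $r=1$. Rescaling gives, for $\b>0$,
\begin{equation}\label{cs2}
\PP(\b,\rho)=\frac12\log\rho+\inf_\chi\ \frac12\int_0^\rho\Big(\b\xi''\chi+\frac\b\chi-\frac1{\rho-r}\Big)dr ,
\end{equation}
over concave nonincreasing $\chi$ that equal $\b(\rho-r)$ near $\rho$. Every such $\chi$ is at most $\b(\rho-r)$. Minimizing the integrand pointwise, we see that
\begin{equation}\label{mini}
\chi(r)=\min\{\b(\rho-r),\D(r)\}\ \text{ is optimal whenever it is concave.}
\end{equation}
Differentiating in $\b$ shows that $\FF(\b)$ is the value of the functional in \eqref{cs1} at $\vartheta=\b^2\xi$ and $y=y_\b$. So $\PP(\b,1)\le\FF(\b)$, with equality in case (A).

Free energies are Lipschitz in the parameters, so they converge uniformly. By the Gibbs variational principle we have, uniformly in $\mu,\b,\rho$,
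\begin{equation}\label{ub}
F_{\b,\rho}(\mu)\le\PP(\b,\rho)+o(1)\le\tfrac{\b^2}2\xi(\rho)+\tfrac12\log\rho+o(1).
\end{equation}
Let $(h^\circ,\xi^\circ)$ be $(h,\xi)$ or $(h_k,\gamma_k^2r^k)$. Apply \eqref{cs1} to the field $\b h+ah^\circ$, with the trial function $y_\b$. For $|a|\le1$ and $\mu$ on $S_1$ this gives
\begin{equation}\label{pert}
F(\mu)+a\mu(h^\circ)\le\FF(\b)+\Big(a\b+\frac{a^2}2\Big)\int_0^1(\xi^\circ)''y_\b\,dr+o(1).
\end{equation}
Finally, let $\mu^a$ be the image of $\mu$ under $\s\mapsto(1+a)\s$. Taylor's formula gives
\begin{equation}\label{dil}
F_{\b,(1+a)^2\rho}(\mu^a)=F_{\b,\rho}(\mu)+a\rho\,\mu(\k)+O(a^2+1/N).
\end{equation}

\subsection{TAP bounds}
Let $\Phi(\s)=(\gamma_k\s^{\otimes k})_{k\ge2}$. Then $h=N^{-1/2}\<g,\Phi\>$ and $\<\Phi(\s),\Phi(\s')\>=\xi(\s\cdot\s')$. For a point $p$ put
\[
a_p(\s)=\Phi(\s)-\Phi(p)-D\Phi(p)[\s-p],\qquad\tilde h_p=N^{-1/2}\<g,a_p\> .
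\]
Let $d=\s-p$ and $d'=\s'-p$. If both are orthogonal to $p$, then
\begin{equation}\label{band}
\<a_p(\s),a_p(\s')\>=\xi(|p|^2+d\cdot d')-\xi(|p|^2)-\xi'(|p|^2)\,d\cdot d' .
\end{equation}
In general, $a_p(\s)=\int_0^1(1-\theta)D^2\Phi(p+\theta d)[d,d]\,d\theta$. Differentiating $\xi(\s\cdot\s')$ twice in each variable then gives
\begin{equation}\label{quad}
|\<a_p(\s),a_p(\s')\>|\le C\big((d\cdot d')^2+(d\cdot p)^2(d'\cdot p)^2\big).
\end{equation}
Write $V(\nu)$ for the Hilbert--Schmidt norm of the covariance matrix of a measure $\nu$.

\begin{lemma}\label{l:up}
Fix $c_0>0$. With probability tending to one, for all $\b,\rho$ and all $\nu$ on $S_\rho$ whose barycenter $m$ satisfies $|m|^2\le\rho-c_0$,
\[
F(\nu)\le\TAP(m)+CV(\nu)^{3/4}+o(1).
\]
\end{lemma}

\begin{proof}
By dilation and Lipschitz continuity, it suffices to treat fixed $\b,\rho$. Fix an integer $L$. Take a $1/L$-net of the ball $\{|p|^2\le\rho-c_0\}$ with at most $(5L)^N$ points. For $p$ in the net, let $\l^p$ be the probability measure proportional to $\exp\{N\s\cdot p/(\rho-|p|^2)\}\,\l_\rho$. The variable
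\[
\int\exp\Big\{N\b\sum_{l\le L}\tilde h_p(\s^l)-\frac{N\b^2}2\Big\|\sum_{l\le L}a_p(\s^l)\Big\|^2\Big\}\,d(\l^p)^{\otimes L}
\]
has mean one. So with probability at least $1-e^{-N}$ it is at most $(5eL)^N$ for every $p$ in the net. On this event, the Gibbs variational principle applied to $\nu^{\otimes L}$ gives
\begin{equation}\label{dv}
\b\nu(\tilde h_p)-\tfrac1ND(\nu\|\l^p)\le\tfrac{\b^2}2\Big(\nu(\|a_p\|^2)+L\|\nu(a_p)\|^2\Big)+\frac{\log(5eL)}L .
\end{equation}

Choose $p$ within $1/L$ of $m$, and write $q=|p|^2$ and $V=V(\nu)$. We evaluate the four terms that involve $\nu$. First, $\nu(\tilde h_p)=\nu(h)-h(m)+O(1/L)$. Second, by Laplace's method, the normalizing constant of $\l^p$ has exponential rate $q/(\rho-q)+\frac12\log(1-q/\rho)$. Hence
\[
-\tfrac1ND(\nu\|\l^p)=-\tfrac1ND(\nu\|\l_\rho)+\tfrac12\log\rho-\tfrac12\log(\rho-q)+O(1/L)+o(1).
\]
Third, $\|a_p(\s)\|^2$ is a smooth function of $\s\cdot p$, equal to $\zeta(q)$ when $\s\cdot p=q$. So $\nu(\|a_p\|^2)=\zeta(q)+O(V+1/L)$. Fourth, integrating \eqref{quad} against $\nu\otimes\nu$ gives $\|\nu(a_p)\|^2\le C(V+L^{-2})^2$. Thus \eqref{dv} becomes
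\[
F(\nu)\le\TAP(m)+C\big(V+LV^2+L^{-1}\log(5eL)\big)+o(1).
\]
This holds simultaneously for all $L\le L_N$, if $L_N\to\infty$ slowly. Take $L=\min(\lceil1/V\rceil,L_N)$.
\end{proof}

\begin{lemma}\label{l:low}
Fix $c_0>0$. With probability tending to one, the following holds for all $\b\ge c_0$, all $\rho$, and all $q\in[c_0,\rho-c_0]$ such that $\b(\rho-r)\le\D(r)$ on $[q,\rho]$. For every $m$ with $|m|^2=q$ there is a measure $\nu_m$ on $S_\rho$ with barycenter $m+o(1)$, such that
\[
V(\nu_m)=o(1)\qquad\text{and}\qquad F(\nu_m)\ge\TAP(m)-o(1).
\]
\end{lemma}

\begin{proof}
By compactness and dilation, we may fix $\b,\rho,q$. First fix $m$ too. Let $\bar\l$ be the uniform measure on the band $\{\s\in S_\rho:\s\cdot m=q\}$, which is a sphere. By \eqref{band}, $\b\tilde h_m$ is a spherical spin glass on this band. Its mixture $\vartheta$ has $\vartheta(1)=\b^2\zeta(q)$, and the hypothesis says that $\vartheta''(r)(1-r)^2\le1$. So $y=1-r$ minimizes the integrand in \eqref{cs1} pointwise, and the limiting free energy is $\vartheta(1)/2$.

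The same is true if the amplitude $a>0$ of the quadratic term of $\vartheta$ is lowered. The mean free energy is convex in $a$. By Gaussian integration by parts, its derivative is $a(1-\E\<R^2\>)+o(1)$, where $R$ is the overlap of two Gibbs samples in the band. Comparing with the left derivative $a$ of the limit, we get $\E\<R^2\>\to0$.

Fix $L$, and let $O$ be the set of $L$-tuples in the band such that $|(\s^l-m)\cdot(\s^{l'}-m)|\le1/L$ for $l\ne l'$. By the above, in probability,
\[
Z_m:=\frac1{NL}\log\int_Oe^{N\b\sum_l\tilde h_m(\s^l)}d\bar\l^{\otimes L}\longrightarrow\frac{\b^2}2\zeta(q).
\]
On $O$ we have $\|\sum_la_m(\s^l)\|^2\le CL$, so $Z_m$ is $C(NL)^{-1/2}$-Lipschitz in $g$. Therefore, for large $N$, the probability that $Z_m\le\frac{\b^2}2\zeta(q)-\e$ is at most $e^{-\e^2NL/C}$. Given $\e$, choose $L\ge\e^{-2}$ so large that we can take a union bound over an $\e$-net of points $m$.

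For $m$ in the net, let $\nu$ be the one-replica marginal of the Gibbs measure restricted to $O$. Superadditivity of relative entropy gives $\b\nu(\tilde h_m)-N^{-1}D(\nu\|\bar\l)\ge Z_m$. Put $d=\s-m$. Apply Jensen's inequality to $L^{-1}\sum_ld^l$ and to $L^{-1}\sum_ld^l\otimes d^l$. This gives
\[
|\nu(d)|^2+\|\nu(d\otimes d)\|_{\rm HS}^2\le C/L .
\]
In particular $\nu(h)=h(m)+\nu(\tilde h_m)+O(\e)$.

Now spread $\nu$ uniformly along meridians over $q\le\s\cdot m\le q+1/N$. This layer has $\l_\rho$-measure $(1-q/\rho)^{N/2}e^{o(N)}$. The resulting measure has the required properties up to $O(\e)+o(1)$, for $m$ and for all points within $\e$ of $m$. Let $\e\to0$ slowly.
\end{proof}

\section{Basic estimates for the dynamics}\label{s:basic}

The next lemma is a Gaussian integration by parts that holds simultaneously for all starting points, including those that depend on $g$. This is possible because we only consider fluctuations around the mean path.

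Fix $\t$ and $\s$. Write $m_s=m_s(\s)$ and, for $s\le\t$,
\[
c(s)=E_\s X_\t\cdot X_s,\qquad\bar c(s)=m_\t\cdot m_s,\qquad R(s)=\partial_sE_\s X_\t\cdot W_s .
\]
For deterministic $\phi$ we have $\int\phi R\,ds=E_\s[X_\t\cdot\int\phi\,dW]$. Hence $R$ is well defined and $\|R\|_{L^2}\le1$.

\begin{lemma}\label{l:ibp}
With probability tending to one, uniformly in $\s,\b,\rho$ and in bounded $\t$,
\begin{align}
E_\s h(X_\t)-h(m_\t)&=\b\int_0^\t\big[\xi'(c)-\xi'(\bar c)\big]R\,ds+o(1),\label{i1}\\
E_\s\nabla h(X_\t)-\nabla h(m_\t)&=\b\int_0^\t\big[\xi''(c)-\xi''(\bar c)\big]m_s\,R\,ds+o(1),\label{i2}\\
E_\s\big[(X_\t-m_\t)\cdot\nabla h(X_\t)\big]&=\b\int_0^\t\big[\xi'(c)-\xi'(\bar c)+\xi''(c)(c-\bar c)\big]R\,ds+o(1).\label{i3}
\end{align}
\end{lemma}

\begin{proof}
Both sides are equicontinuous in $\t$ by (D1), so we fix $\t$. Let $a(z)$ be one of
\[
\Phi(z),\qquad D\Phi(z)[w]\ \ (|w|\le2),\qquad D\Phi(z)[z].
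\]
Then $N^{-1/2}\<g,a(z)\>$ is $h(z)$, $w\cdot\nabla h(z)$ or $z\cdot\nabla h(z)$, respectively. Put $A=E_\s a(X_\t)-a(m_\t)$. With $\psi(r)=\xi'(r)+r\xi''(r)$, let $\Lambda$ be, respectively,
\[
\b\int[\xi'(c)-\xi'(\bar c)]R,\qquad\b\int[\xi''(c)-\xi''(\bar c)](w\cdot m_s)R,\qquad\b\int[\psi(c)-\psi(\bar c)]R .
\]
It suffices to show that $\EE=N^{-1/2}\<g,A\>-\Lambda$ tends to zero uniformly. The first two cases give \eqref{i1} and \eqref{i2}. The third case minus the second, with $w=m_\t$, gives \eqref{i3}.

\emph{Step 1: $A$ is small.} The kernel $\<a(z),a(z')\>$ is a smooth function of $z\cdot z'$, $z\cdot w$ and $z'\cdot w$. Expand $\|A\|^2$ using two independent copies of $X_\t$. By (D2), the four resulting terms cancel up to $CN^{-1/2}$. So $\|A\|\le CN^{-1/4}$.

\emph{Step 2: the divergence of $A$.} Put $Z=\int_0^\t D\Phi(X_s)[dW_s]$. By Girsanov's formula, the derivative of $E_\s\phi(X_\t)$ in the direction $g'$ is $\b\sqrt N\,E_\s[\phi(X_\t)\<g',Z\>]$. Hence
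\begin{equation}\label{div}
N^{-1/2}\operatorname{div}_gA=\b\,E_\s\big\<a(X_\t)-Da(m_\t)[X_\t],\,Z\big\> .
\end{equation}
By It\^o's isometry and (D1), replacing $Z$ by a Riemann sum of mesh $\eta$ changes \eqref{div} by at most $C\sqrt\eta$. The terms of the sum are computed from
\[
\<\Phi(z),D\Phi(X_s)[\omega]\>=\xi'(z\cdot X_s)\,z\cdot\omega
\]
and its derivatives in $z$, where $\omega$ is an increment of $W$. The products $m_\t\cdot\omega$ and $w\cdot\omega$ are $O(N^{-1/2})$ in $L^2$. So only terms containing the factor $X_\t\cdot\omega$ survive. By (D2), we may replace every scalar product by its mean. The term $a(X_\t)$ then contributes the part of $\Lambda$ that involves $c$, and $Da(m_\t)[X_\t]$ contributes the part that involves $\bar c$. Let $N\to\infty$ and then $\eta\to0$. We obtain $N^{-1/2}\operatorname{div}_gA=\Lambda+o(1)$, uniformly in $(\s,w,\b,\rho)$ and in $L^1$ with respect to $g$.

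\emph{Step 3: uniformity.} By (D1), $\EE$ is $C$-Lipschitz in $(\s,w,\b,\rho)$ and $CN^{-1/2}$-Lipschitz in $g$. Take an $\e$-net of these parameters. Let $j$ run over pairs formed by a point of the net and a sign, and let $\EE_j$ and $A_j$ include that sign. There are at most $e^{C_\e N}$ indices. For $M>0$, let $p_j$ be the probability weights proportional to $e^{MN\EE_j}$. Then
\[
\sum_jp_j\EE_j\ge\max_j\EE_j-C_\e/M,\qquad|\nabla_g\log p_j|\le CM\sqrt N .
\]
Gaussian integration by parts and Steps 1 and 2 give
\[
\E\sum_jp_j\EE_j=N^{-1/2}\,\E\sum_jp_j\<\nabla_g\log p_j,A_j\>+o(1)\le CMN^{-1/4}+o(1).
\]
Let $N\to\infty$, then $M\to\infty$, then $\e\to0$. We conclude that $\E\sup|\EE|\to0$.
\end{proof}

\section{Metastable states. Proofs}\label{s:proofs}

\subsection{Proof of Proposition \ref{p:struct}}
Let $\s\sim\mu_N$. By (D1), the pair $(\CC_\s(\cdot),\k(\s))$ is tight. Pass to a subsequence and couple the starting points so that this pair converges almost surely, locally uniformly in time, to a limit $(\CC,\k)$. Pass to a further subsequence so that the conclusions of Lemma \ref{l:rev} hold almost surely after taking $E_\s$, at rational times and hence at all times. For (i) of that lemma we take $\phi_N=h$ and $\phi_N=\k$, and use absolute values. We now argue on a fixed outcome.

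The kernel $\CC(s+t)=\lim m_s\cdot m_t$ is positive semidefinite. So $\CC$ is nonnegative and convex. Being bounded, it decreases from $\rho$ to a limit $q\ge0$. In particular,
\begin{equation}\label{cauchy}
\lim_N|m_t-m_s|^2=\CC(2t)+\CC(2s)-2\CC(t+s)\longrightarrow0\qquad(s,t\to\infty).
\end{equation}
Apply Lemma \ref{l:ibp} with $\t=t$, and put $u=t-s$. By Lemma \ref{l:rev}, we have $c\to\CC(u)$ and $\bar c\to\CC(2t-u)$. Also $\int_0^sR\to\CC(t-s)-\CC(t)$, so $R$ converges weakly in $L^2$ to $-\CC'(u)$. The other factors in \eqref{i1}--\eqref{i3} are equicontinuous in $s$. So we may replace $R\,ds$ by the positive measure $\omega(du)=-\CC'(u)\,du$.

Taking expectations in \eqref{sde} gives
\begin{equation}\label{mean}
\dot m_t=\b E_\s\nabla h(X_t)-\k\,m_t+o(1).
\end{equation}
Take the scalar product with $m_t$. Use \eqref{i3} and $\b E_\s X_t\cdot\nabla h(X_t)=\k\rho-1+o(1)$. With $c=\CC(u)$ and $\bar c=\CC(2t-u)$, we get
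\begin{equation}\label{mct}
\CC'(2t)=\k\big(\rho-\CC(2t)\big)-1-\b^2\int_0^t\big[\xi'(c)-\xi'(\bar c)+\xi''(c)(c-\bar c)\big]\omega(du).
\end{equation}
At $t=0$ this reads $\CC'(0)=-1$, so $q<\rho$. As $t\to\infty$, we have $\CC'(2t)\to0$, and the integral tends to $(\rho-q)(\xi'(\rho)-\xi'(q))$ by dominated convergence. Therefore $\k=\Psi(q)$.

Next let $r=\CC(2t)$ with $t>0$. The bracket in \eqref{mct} increases if $\bar c$ is lowered to $r$. It then equals $\frac d{dc}[(c-r)(\xi'(c)-\xi'(r))]$, which is nonnegative for $c\ge r$. So the integral is at most $(\rho-r)(\xi'(\rho)-\xi'(r))$, and
\[
0\ge\CC'(2t)\ge(\rho-r)\big(\k-\Psi(r)\big).
\]
Thus $\Psi\ge\Psi(q)$ on $(q,\rho)$, and so $\Psi'(q)\ge0$. This is the inequality in (ii).

Finally, let $t\to\infty$ after $N\to\infty$ in \eqref{i1} and \eqref{i2}, and use \eqref{cauchy}. We obtain
\begin{gather*}
h(\s)-h(m_t)-\b\zeta(q)\to0,\\
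E_\s\nabla h(X_t)-\nabla h(m_t)-\b\big[\xi'(\rho)-\xi'(q)-\xi''(q)(\rho-q)\big]m_t\to0 .
\end{gather*}
Insert the second relation and $\k=\Psi(q)$ in \eqref{mean}, and integrate over $[t,t+1]$. By \eqref{cauchy}, the left side tends to zero and $m$ is asymptotically constant on this interval. What remains is $\nabla\TAP(m_t)\to0$. Since $|m_t|^2\to q$ in the same double limit, the proposition follows for every $\t_N\to\infty$ slowly enough.\qed

\subsection{Proof of Proposition \ref{p:count}}
If $q=0$, then $h_*=0$ and $\MM_N$ is eventually a single point. Also $\PP(\b,\rho)=f(0)$ by \eqref{mini}, so the claim holds.

Let $q>0$. For $m\in\MM_N$, let $\nu_m$ be given by Lemma \ref{l:low}, after rescaling $m$ by a factor $1+o(1)$. Steps 1 and 2 apply to any sequence $m\in\MM_N$, so their conclusions are uniform over $\MM_N$.

\emph{Step 1: $\nu_m$ is metastable.} Let $J(t)=F(\nu_mP_t)-F(\nu_m)$. This is bounded, by \eqref{ub} and Lemma \ref{l:low}. By (D3), there is a coupling $(\s,\s')$ of $\nu_m$ and $\nu_mP_t$ with $w^2:=E|\s-\s'|^2\le tJ(t)$. The barycenter moves by at most $w$, which is small when $t$ is small. Expanding the covariance of $\s'=\s+(\s'-\s)$ gives
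\[
V(\nu_mP_t)\le V(\nu_m)+2V(\nu_m)^{1/2}w+w^2=w^2+o(1).
\]
Since $\nabla\TAP(m)\to0$, Lemmata \ref{l:up} and \ref{l:low} give, for small $t$,
\[
J(t)\le Cw^2+Cw^{3/2}+o(1)\le C\big(tJ(t)\big)^{3/4}+o(1).
\]
So $\limsup_NJ(t)\le Ct^3$. By (D3), $I(\nu_mP_s)\le e^{CT}J(t)/t$ for $t\le s\le T$. Hence $\limsup_NJ(T)\le Ct^3+CTe^{CT}t^2$. Let $t\downarrow0$.

\emph{Step 2: $\nu_m(\k)\to\Psi(q)$.} Apply Lemma \ref{l:up} to the dilated measure $\nu_m^a$. By \eqref{dil}, and because $\nabla\TAP(m)\to0$ and $2\partial_\rho f=\Psi$,
\[
F(\nu_m)+a\rho\,\nu_m(\k)\le\TAP(m)+a\rho\Psi(q)+Ca^2+o(1).
\]
Use Lemma \ref{l:low}, and let $a\to0$ from both sides.

\emph{Step 3: a sample determines the center.} Choose $m$ uniformly in $\MM_N$, and then $X_0\sim\nu_m$. Let $\bar\nu$ be the law of $X_0$. With $\mathcal I$ denoting mutual information,
\begin{equation}\label{mix}
F(\bar\nu P_t)=\frac1{|\MM_N|}\sum_{m\in\MM_N}F(\nu_mP_t)+\frac1N\mathcal I(m;X_t).
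\end{equation}
The last term is nonincreasing in $t$, so $\bar\nu$ is metastable by Step 1. Apply Proposition \ref{p:struct} to $\bar\nu$, and write $\hat m=m_{\t_N}(X_0)$ and $\hat q=|\hat m|^2$.

Since $V(\nu_m)\to0$, we have $X_0\cdot m\to q$ in probability. Apply Lemma \ref{l:rev}(i) to $\nu_m$ and the function $\s\mapsto\s\cdot m$. For $\t_N\to\infty$ slowly enough, it gives $\hat m\cdot m\to q$. Consequently
\[
|\hat m-m|^2=\hat q-q+o(1),
\]
and in particular $\hat q\ge q-o(1)$. By hypothesis, $\Psi$ is strictly increasing on $[q,\rho)$. Hence
\[
\k(X_0)=\Psi(\hat q)+o(1)\ge\Psi(q)-o(1)
\]
in probability. The left side is bounded, and its mean tends to $\Psi(q)$ by Step 2. So $\k(X_0)\to\Psi(q)$, which forces $\hat q\to q$ and $|\hat m-m|\to0$.

As $\MM_N$ is $\e$-separated, $m$ can be recovered from $X_0$ with probability tending to one. Since $\log|\MM_N|=O(N)$, Fano's inequality gives $\mathcal I(m;X_0)\ge\log|\MM_N|-o(N)$. Insert this in \eqref{mix} at $t=0$, and use \eqref{ub} and Lemma \ref{l:low}:
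\[
\PP(\b,\rho)\ge\b h_*+f(q)+\tfrac1N\log|\MM_N|-o(1).
\]
This holds along a further subsequence of any subsequence, which proves the proposition.\qed

\subsection{Proof of Proposition \ref{p:lin}}
It suffices to prove the inequality along a further subsequence of any subsequence.

\subsubsection{Reduction to a single type of state}
Apply Proposition \ref{p:struct}, and write $m(\s)=m_{\t_N}(\s)$. There is a set of $\mu_N$-measure $1-o(1)$ on which its conclusions hold uniformly. Partition this set according to the value of $(|m(\s)|^2,h(m(\s)))$, using squares of side $1/\log N$. Take its complement as one more piece. Let $p_j$ be the masses of the pieces and $\mu^j$ the conditional measures. There are $e^{o(N)}$ pieces, so
\[
F(\mu_N)\le\sum_jp_jF(\mu^j)+o(1).
\]
On the exceptional piece, $h$ is bounded and $F\le\FF(\b)+o(1)$. So it suffices to prove the inequality for an arbitrary sequence $\mu$ of non-exceptional pieces. We will not need these pieces to be metastable.

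After passing to a subsequence, we have the following, uniformly on the support of $\mu$:
\begin{equation}\label{type}
\begin{gathered}
|m(\s)|^2\to q,\qquad h(m(\s))\to h_*,\qquad\nabla\TAP(m(\s))\to0,\\
h(\s)\to h_*+\b\zeta(q),\qquad\k(\s)\to\Psi(q).
\end{gathered}
\end{equation}
Moreover $\b(1-q)\le\D(q)$. Since $\k$ is bounded and $\Psi(q)\ge1/(1-q)$, we also have $1-q\ge c$. Here and below, $c>0$ depends only on $\xi$ and $\b_f$.

\subsubsection{Above the dynamical temperature}
Let $\b\le\b_1$, where $\b_1=\b_f$ in case (B) and $\b_1=\b_d/2$ in case (A). Then $\FF(\b)=\b^2\xi(1)/2$ and $e(\b)=\b\xi(1)$.

If $q=0$, then $h_*=0$ and $\mu(h)\to e(\b)$, and the inequality follows from \eqref{ub}. Suppose $q>0$. We have $|\nabla h(m)|\le(2\sqrt{\xi''(0)}+C|m|+o(1))|m|$. So $\nabla\TAP\to0$ implies
\[
\frac1{1-q}+\b^2\xi''(q)(1-q)\le2\b\sqrt{\xi''(0)}+C\sqrt q .
\]
Since $\b\sqrt{\xi''(0)}\le\b_1/\b_d<1$, this forces $q\ge c$. By the definition of $\b_d$,
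\[
\Psi(q)-\Psi(0)\ge(1-\b_1^2/\b_d^2)\,q\ge c .
\]
Now \eqref{dil} and the second bound in \eqref{ub} give $F(\mu)+a\Psi(q)\le\FF(\b)+a\Psi(0)+Ca^2+o(1)$. Taking $a>0$ small, we get $\FF(\b)-F(\mu)\ge c-o(1)$. As $e(\b)-\mu(h)$ is bounded, the inequality holds with $K$ large.

\subsubsection{The cascading phase}
It remains to treat case (A) with $\b\ge\b_d/2$. Put $\ell=\b(1-q)\ge c$. Let $\theta>0$ be a small constant, fixed below, and let $b=\b-\theta$. For $a\in[b,\b]$ define
\[
\rho_a=q+\ell/a,\qquad\ell_a(r)=a(\rho_a-r)=\ell+a(q-r),\qquad w_a=(1-\ell_a/\D)_+ .
\]
Then $\rho_\b=1$, and $\rho_a\in[1,3/2)$ for small $\theta$. By \eqref{gradtap}, the points $m(\s)$ also satisfy $\nabla\TAP_{a,\rho_a}\to0$.

Take $\theta\le\D(3/2)/2$. The function $\D-\ell_a$ is concave on $[0,1]$ and nonnegative at $q$. For $r\in[1,\rho_a]$ we have $\ell_a(r)\le\ell_a(1)\le\theta$, so
\begin{equation}\label{pos}
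\D(1)-\ell_a(1)\ge\D(1)/2,\qquad\text{and}\qquad\ell_a<\D\ \text{ on }(q,\rho_a].
\end{equation}
In particular $\min(\ell_a,\D)$ is concave on $[0,1]$ and linear on $[q,\rho_a]$. It is therefore concave on $[0,\rho_a]$. Let $G=\int_0^q\D^{-1}dr$. Evaluating \eqref{cs2} by means of \eqref{mini} gives
\begin{equation}\label{gamma}
\PP(a,\rho_a)=f_{a,\rho_a}(q)+aG+\Gamma(a),\qquad\Gamma(a)=a\int_0^q\frac{w_a^2}{2\ell_a}\,dr .
\end{equation}
In the same way, the definition of $e(\b)$ and \eqref{type} give
\begin{equation}\label{energy}
e(\b)-\lim\mu(h)=G-h_*-\int_0^q\frac{w_\b}\D\,dr .
\end{equation}

Fix $\e>0$. Let $\MM_N$ be a maximal $\e$-separated subset of $\{m(\s):\s\in\operatorname{supp}\mu\}$. By \eqref{pos}, Proposition \ref{p:count} applies with the parameters $(b,\rho_b)$. Together with \eqref{gamma}, it yields
\begin{equation}\label{sigma}
\limsup_N\tfrac1N\log|\MM_N|\le b(G-h_*)+\Gamma(b).
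\end{equation}

Run the original dynamics from $X_0\sim\mu$, and label $X_0$ by a point of $\MM_N$ within $\e$ of $m(X_0)$. Given the label, the law of $X_{\t_N}$ has its barycenter within $\e$ of the label. Its covariance is an average of covariances given $X_0$, plus the covariance of $m(X_0)$. By (D2), it therefore has $V\le\e^2+o(1)$, provided $\t_N\to\infty$ slowly. Lemma \ref{l:up} bounds the free energy of each of these conditional laws. Mixing them adds at most $N^{-1}\log|\MM_N|$. Hence
\[
F(\mu)\le F(\mu P_{\t_N})\le\b h_*+f_{\b,1}(q)+C\e+\tfrac1N\log|\MM_N|+o(1).
\]
Use \eqref{sigma}, let $\e\to0$, and subtract the result from \eqref{gamma} at $a=\b$:
\begin{equation}\label{almost}
\FF(\b)-\limsup_NF(\mu)\ge\theta(G-h_*)+\Gamma(\b)-\Gamma(b).
\end{equation}
In view of \eqref{energy} and \eqref{almost}, the proposition follows with $K=1/\theta$ once we show that
\begin{equation}\label{last}
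\Gamma'(a)+\int_0^q\frac{w_\b}\D\,dr\ge0\qquad\text{for }a\in[b,\b].
\end{equation}

Differentiating \eqref{gamma}, we find that the left side of \eqref{last} equals
\[
\int_0^q\Big[\frac{\ell\,w_a(1+\ell_a/\D)}{2\ell_a^2}-\frac{w_a-w_\b}\D\Big]dr .
\]
By concavity, the set $\{r\in[0,q]:\ell_a(r)\le\D(r)\}$ is an interval $[r_0,q]$. On $[0,q]$ we have $0\le w_\b\le w_a$, so the integrand vanishes outside $[r_0,q]$. Inside it, concavity and \eqref{pos} give $\D(r)-\ell_a(r)\ge(r-r_0)\D(1)/2$. Hence, on $[r_0,q]$,
\[
w_a(r)\ge\frac{\D(1)}{2\D(0)}(r-r_0),\qquad w_a(r)-w_\b(r)\le\frac{\theta(q-r)}{\D(r)},\qquad\ell_a(r)\le\b .
\]
The integral is therefore at least
\[
\Big(\frac{\ell\,\D(1)}{8\b^2\D(0)}-\frac{\theta\,\xi''(1)}2\Big)(q-r_0)^2 .
\]
This is nonnegative if $\theta$ is small enough, depending only on $\xi$ and $\b_f$.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:thm}

Write $\delta_\b(\mu)=\FF(\b)-F_{\b,1}(\mu)$, and fix $\e_0>0$. We claim that there are $\eta>0$ and $N_0$ such that, for $N\ge N_0$, $g\in\Omega_N$, $\b\le\b_f$ and every $\mu$ on $S_1$,
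\begin{equation}\label{unif}
I_\b(\mu)\le\eta\quad\Longrightarrow\quad e(\b)-\mu(h)\le K\delta_\b(\mu)+\e_0 .
\end{equation}
Otherwise there is a sequence of counterexamples with $N\to\infty$, $\b_N\to\b$ and $I_{\b_N}(\mu_N)\to0$. The quantities $\sqrt{I_\b(\mu)}$, $\delta_\b(\mu)$ and $e(\b)$ are Lipschitz in $\b$, so we may replace $\b_N$ by $\b$. By (D3), $\mu_N$ is then metastable. This contradicts Proposition \ref{p:lin}.

Now let $\delta(t)=\delta_{\b_t}(\mu_t)$. Then $\delta(0)=0$, and by (D3)
\[
\dot\delta=\dot\b_t\big(e(\b_t)-\mu_t(h)\big)-I_{\b_t}(\mu_t).
\]
On $\Omega_N$ the factor in parentheses is at most a constant $C_0$. Take $v=\eta/C_0$. At times when $I_{\b_t}(\mu_t)>\eta$, we have $\dot\delta\le0$. At all other times \eqref{unif} applies. So for almost every $t$,
\[
\dot\delta\le\dot\b_t\,(K\delta_++\e_0),
\]
and Gronwall's lemma gives
\begin{equation}\label{small}
\delta(t)\le\e_0\b_fe^{K\b_f}\qquad\text{for all }t\ge0 .
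\end{equation}

By \eqref{ub},
\[
\tfrac1ND(\mu_t\|\pi_{\b_t})=\sup_\mu F_{\b_t,1}(\mu)-F_{\b_t,1}(\mu_t)\le\delta(t)+o(1).
\]
Applying \eqref{pert} with both signs of $a$ gives, for $0<a\le1$,
\begin{equation}\label{comp}
\Big|\mu_t(h^\circ)-\b_t\int_0^1(\xi^\circ)''y_{\b_t}dr\Big|\le Ca+\frac{\delta(t)+o(1)}a .
\end{equation}
Take $h^\circ=h$. Choose $a$ small and then $\e_0$ small. This proves Theorem \ref{t:main}.\qed

\begin{proof}[Proof of Corollary \ref{c:gs}]
Under (A), $e(\b)$ increases to $e_\infty=\int_0^1\sqrt{\xi''}$ as $\b\to\infty$. So $\FF(\b)\le\b e_\infty$. Restrict the partition function to a cap of radius $\eta$ around a maximizer of $h$. This gives
\[
\b\big(\max_{S_1}h-C\eta\big)-\log(C/\eta)\le\b e_\infty+o(1),
\]
with $C$ independent of $\b$. Taking $\eta$ small and then $\b$ large, we get $\max_{S_1}h\le e_\infty+o(1)$ in probability.

Choose $\b_f$ with $e(\b_f)\ge e_\infty-\e/3$. Apply Theorem \ref{t:main} with $\e/3$, and put $T=\b_f/v$. Given $g\in\Omega_N$, the variance of $h(X_T)$ is $O(1/N)$, by (D1), (D2) and the Poincar\'e inequality for $\l_1$. The corollary follows.
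\end{proof}

\section{Aging. Proof of Theorem \ref{t:fdt}}\label{s:aging}

We now have the input that the argument of \cite{FMPP} requires: each component of the energy is close to its equilibrium value. Indeed, take $h^\circ=h_k$ in \eqref{comp}, and note that
\[
\int_0^1k(k-1)r^{k-2}y_\b(r)\,dr=k\int_0^1r^{k-1}x_\b(r)\,dr .
\]
Since $|h_k|\le\|g\|$, the complement of $\Omega_N$ contributes $o(1)$ to expectations. So by \eqref{small}, if $v$ is small enough, then for every schedule of speed $v$ and every $t$,
\begin{equation}\label{stat}
\limsup_{N\to\infty}\Big|\E\,h_k(X_t)-k\gamma_k^2\,\b_t\int_0^1x_{\b_t}(r)\,r^{k-1}dr\Big|\le k\gamma_k^2\,\e .
\end{equation}

We compute the same expectation from the dynamics. Let $\Phi_k(\s)=\gamma_k\s^{\otimes k}$. Gaussian integration by parts in $g_k$ and Girsanov's formula give, as in \eqref{div},
\[
\E\,h_k(X_t)=\E\Big\<\Phi_k(X_t),\int_0^t\b_sD\Phi_k(X_s)[dW_s]\Big\> .
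\]
Replace the It\^o integral by a Riemann sum of mesh $\eta$, at a cost of at most $C\sqrt\eta$. The terms of the sum are
\[
k\gamma_k^2\,\b_s\,(X_t\cdot X_s)^{k-1}\,X_t\cdot(W_{s+\eta}-W_s).
\]
The overlap $X_t\cdot X_s$ has variance $O(1/N)$ under the full law. This follows from (D2) for the noise, and from (D1) together with the Poincar\'e inequalities for $\l_1$ and for the Gaussian measure. We may therefore replace it by $\CC_N(t,s)$. The function $\CC_N(t,\cdot)$ is equicontinuous, and $\|\RR_N(t,\cdot)\|_{L^2}\le1$. Letting $N\to\infty$ and then $\eta\to0$, we obtain
\[
\E\,h_k(X_t)=k\gamma_k^2\int_0^t\b_s\RR_N(t,s)\,\CC_N(t,s)^{k-1}ds+o(1).
\]
Comparison with \eqref{stat} proves the theorem.\qed

\end{document}
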